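\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[text={6in,9in},centering]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\KO}[1]{\ensuremath{(\mathrm{KO}_{#1})}}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\dn}{\partial_{\mathbf n}}

\begin{document}

\title[Sharp uniqueness for fast diffusion on manifolds]{Sharp uniqueness for fast diffusion on manifolds:\\ the critical integrability exponent\\ and the Keller--Osserman property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
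We determine all noncompact Riemannian manifolds $M$ and all exponents $q$ for which distributional solutions in $L^q_{\loc}$ of the fast diffusion equation $u_t=\Delta u^m$, $0<m<1$, are determined by their initial data. This happens if and only if $\Delta W=W^{1/m}$ has no positive solution on $M$ and
\[
q\ge \gamma_m:=\max_{c>0}\Big(\frac1{1+c}+\frac{m\,c^m}{1+c^m}\Big)\in(1,1+m).
\]
It is enough to impose the integrability on one of $u^+$, $u^-$. In particular, nonnegative solutions are unique in $L^1_{\loc}$ exactly on these manifolds. For $q<\gamma_m$ we construct nontrivial solutions in $C([0,\infty);L^q)$ with compact support in space and time. Hence the restriction to strong solutions in the theorem of Herrero and Pierre cannot be dropped, even on the real line. On complete manifolds the condition on $M$ follows from Grigor'yan's volume test, but it is strictly stronger than stochastic completeness. These results sharpen those of Grillo, Muratori and Punzo, who proved uniqueness of strong solutions and of nonnegative $L^2_{\loc}$ solutions under a Ricci curvature bound.
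\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with uniqueness for the \emph{fast diffusion equation}
\begin{equation}\label{cauchy}
\begin{cases}
u_t=\Delta u^m & \text{in } M\times(0,\infty),\\
u=u_0 & \text{on } M\times\{0\}.
\end{cases}
\end{equation}
Here $m\in(0,1)$, $u_0\in L^1_{\loc}(M)$, and $M$ is a connected, noncompact Riemannian manifold without boundary, of dimension $n\ge1$ and with volume measure $\mu$. We do not assume that $M$ is complete unless we say so. The powers $r^m$ and $r^{1/m}$ are extended to $r<0$ as odd functions, and $r^\pm:=\max\{\pm r,0\}$. No condition at infinity is imposed on data or solutions.

On $\R^n$, Herrero and Pierre \cite{HP} solved \eqref{cauchy} for all locally integrable data. They proved uniqueness among \emph{strong} solutions in $C([0,\infty);L^1_{\loc})$, those for which $u_t$ is locally integrable at positive times. That hypothesis gives access to Kato's inequality. For $m>(n-2)^+/n$, continuous nonnegative solutions were classified by Dahlberg and Kenig \cite{DK}. Recently Boudaoud, de Pablo and Quir\'os \cite{BPQ} showed that the Herrero--Pierre solutions with nonnegative data are strong for every $m\in(0,1)$. These results do not say whether there are other, merely distributional, solutions.

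On manifolds, Grillo, Ishige and Muratori \cite{GIM} proved that uniqueness of nonnegative \emph{bounded} solutions is equivalent to stochastic completeness. For unbounded solutions, after a result of Bianchi and Setti \cite{BS}, the closest work to ours is that of Grillo, Muratori and Punzo \cite{GMP}. They consider complete manifolds whose radial Ricci curvature is bounded below by that of a stochastically complete model with nondecreasing warping function. There they prove uniqueness of strong solutions, and of distributional solutions which are \emph{nonnegative} and lie, together with their data, in $L^2_{\loc}$ \cite[Theorems 1.5 and 1.6]{GMP}. Both results are deduced from a nonexistence theorem for
\begin{equation}\label{ell}
\Delta W=W^p\qquad\text{in } M,\qquad p>1 .
\end{equation}

We replace the sign condition, the exponent $2$ and the curvature bound by conditions which are necessary and sufficient. The critical exponent does not depend on $M$ or on its dimension. It is
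\begin{equation}\label{gamma}
\gamma=\gamma_m:=\max_{c>0}\left(\frac1{1+c}+\frac{m\,c^m}{1+c^m}\right).
\end{equation}
The function in brackets tends to $1$ as $c\to0$, exceeds $1$ for small $c$, and tends to $m$ as $c\to\infty$. So the maximum is attained and $1<\gamma<1+m$. For example, $\gamma_{1/2}\approx1.045$. Our main result, Theorem \ref{main}, is a consequence of the first three of the following statements.
\begin{itemize}
\item Theorem \ref{kato}: on every manifold, Kato's inequality holds for distributional solutions whose positive \emph{or} negative part is in $L^\gamma_{\loc}$.
\item Theorem \ref{equiv}: such solutions are unique exactly when \eqref{ell} with $p=1/m$ has no positive solution.
\item Theorem \ref{wild}: on every manifold, uniqueness fails in $C([0,\infty);L^q(M))$ for each $q<\gamma$.
\item Theorem \ref{geom}: on complete manifolds, the nonexistence property for \eqref{ell} follows from a volume bound, but not from stochastic completeness.
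\end{itemize}

\begin{remark}
Several ideas come from elsewhere. Theorem \ref{wild} is proved by convex integration with the staircase laminates of Faraco \cite{F}. The expression in \eqref{gamma} arises, in the same way, in the construction by Colombo and Tione \cite{CT} of very weak $(1+m)$-harmonic functions of infinite energy. Dong and Li \cite{DL} realize the two splittings of a staircase by oscillations in space and in time, to disprove Sobolev estimates for the linear equation $u_t=a\,u_{xx}$.

Our main new point is that the exponent given by laminates is the true threshold, endpoint included. To prove this we work with potentials of solutions, as in \cite{P}, and use a parabolic analogue of \v Sver\'ak's quasiconvex integrands \cite{S}, which we establish by a contact-set argument of Aleksandrov type. We then superpose these integrands over all scales, much as Burkholder's function is obtained in \cite{BM}; see also \cite{Gu}. The passage from Kato's inequality to \eqref{ell} is that of \cite{GIM,GMP}.
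\end{remark}

\subsection{Statements of the main results}

We use the notion of solution of \cite{GMP}.

\begin{definition}[Solutions]\label{defsol}
A \emph{distributional solution} of \eqref{cauchy} is a function $u\in L^1_{\loc}(M\times[0,\infty))$ such that $u_t=\Delta u^m$ in $\mathcal D'(M\times(0,\infty))$ and
\[
\operatorname*{ess\,lim}_{t\to0^+}\int_M u(t)\,\psi\,d\mu=\int_M u_0\,\psi\,d\mu\qquad\forall\psi\in C_c^\infty(M).
\]
It is \emph{strong} if $u_t\in L^1_{\loc}(M\times(0,\infty))$. It is \emph{admissible} if at least one of $u^+$, $u^-$ belongs to $L^\gamma_{\loc}(M\times[0,\infty))$.
\end{definition}

Every nonnegative distributional solution is admissible.

\begin{definition}[Keller--Osserman property]
Let $p>1$. We say that $M$ satisfies \KO{p} if \eqref{ell} has no positive solution $W\in C^2(M)$.
\end{definition}

\begin{theorem}[Sharp uniqueness]\label{main}
Let $m\in(0,1)$ and $q\in[1,\infty]$. Problem \eqref{cauchy} has at most one distributional solution in $L^q_{\loc}(M\times[0,\infty))$ for every $u_0\in L^1_{\loc}(M)$ if and only if $q\ge\gamma_m$ and $M$ satisfies \KO{1/m}. If either condition fails, uniqueness fails already for $u_0=0$.
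\end{theorem}

The uniqueness assertion has a local part, in which the geometry plays no role, and a global part.

\begin{theorem}[Kato's inequality]\label{kato}
Every admissible solution belongs to $C([0,\infty);L^1_{\loc}(M))$. Any two admissible solutions $u,v$, with arbitrary data, satisfy
\begin{equation}\label{katoineq}
\partial_t(u-v)^+\le\Delta(u^m-v^m)^+\qquad\text{in }\mathcal D'(M\times(0,\infty)).
\end{equation}
\end{theorem}

\begin{theorem}[Comparison and uniqueness]\label{equiv}
The following are equivalent.
\begin{itemize}
\item[(a)] $M$ satisfies \KO{1/m}.
\item[(b)] Admissible solutions $u,v$ with data $u_0\le v_0$ satisfy $u\le v$.
\item[(c)] For every nonnegative $u_0\in L^1_{\loc}(M)$, problem \eqref{cauchy} has at most one nonnegative distributional solution.
\item[(d)] Strong solutions $u,v$ with $u(t)-v(t)\to0$ in $L^1_{\loc}(M)$ as $t\to0^+$ coincide.
\end{itemize}
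\end{theorem}

On complete manifolds the solution in (c) exists, by \cite[Subsection 3.3]{GMP}. The curvature hypothesis of \cite{GMP} implies (a), by \cite[Theorem 1.7]{GMP}. Thus Theorem \ref{equiv} contains both uniqueness theorems of that paper.

Below the critical exponent, uniqueness fails for local reasons.

\begin{theorem}[Nonuniqueness]\label{wild}
Let $1\le q<\gamma_m$. Let $\bar u$ be a distributional solution of \eqref{cauchy} which is continuous in a nonempty open set $\mathcal V\subset M\times(0,\infty)$; for instance, $\bar u\equiv0$. Then there are infinitely many distributional solutions $u$ with the same datum such that $u-\bar u$ belongs to $C([0,\infty);L^q(M))$ and has compact support in $\mathcal V$.
\end{theorem}

In particular, \cite[Theorem 2.3]{HP} is false without its hypothesis on $u_t$, for all $n\ge1$ and $m\in(0,1)$.

Our last result concerns the property \KO{p} itself. We write $B_r$ for the geodesic ball of radius $r$ about a fixed point.

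\begin{theorem}[Volume growth and stochastic completeness]\label{geom}\
\begin{itemize}
\item[(i)] If $M$ is complete and
\begin{equation}\label{vol}
\int_1^\infty\frac{r\,dr}{\log(2+\mu(B_r))}=\infty,
\end{equation}
then $M$ satisfies \KO{p} for every $p>1$.
\item[(ii)] In each dimension $n\ge3$ there is a complete, stochastically complete manifold on which \KO{p} fails for every $p>1$.
\end{itemize}
\end{theorem}

Condition \eqref{vol} is Grigor'yan's test for stochastic completeness \cite[Theorem 9.1]{Gri}. Under the stronger assumption $\liminf_{r\to\infty}r^{-2}\log\mu(B_r)<\infty$, assertion (i) is due to Pigola, Rigoli and Setti \cite{PRS}. By (ii), the characterization in \cite{GIM} does not extend from bounded to locally bounded solutions, even on complete manifolds.

\subsection{Plan of the paper}
Section \ref{sec:max} proves a maximum principle at the exponent $\gamma$, from which Theorem \ref{kato} is deduced in Section \ref{sec:kato}. Section \ref{sec:wild} contains the proof of Theorem \ref{wild}. Section \ref{sec:ell} deals with the elliptic equation and Theorem \ref{geom}. Theorems \ref{equiv} and \ref{main} are proved in Section \ref{sec:uniq}.

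\section{A maximum principle at the critical exponent}\label{sec:max}

Let $\Omega\Subset M$ be an open set with smooth boundary and let $\tau>0$. Put $\Omega_\tau:=\Omega\times(0,\tau)$ and $\mathcal T:=\{\psi\in C^\infty(\overline\Omega):\psi=0\text{ on }\partial\Omega\}$. This section is devoted to the following result.

\begin{proposition}\label{maxp}
Let $w\in L^\infty(\Omega_\tau)$, and let $u\in L^1(\Omega_\tau)$ be such that $u^+$ or $u^-$ belongs to $L^\gamma(\Omega_\tau)$. Suppose that $Z\in W^{1,1}((0,\tau);L^1(\Omega))$ satisfies $Z(0)\le0$, $Z_t\le u^m-w^m$ and, for a.e.\ $t$,
\begin{equation}\label{subZ}
\int_\Omega Z(t)\,\Delta\psi\,d\mu\ge\int_\Omega(u-w)(t)\,\psi\,d\mu\qquad\forall\psi\in\mathcal T,\ \psi\ge0 .
\end{equation}
Then $Z\le0$.
\end{proposition}

The usual energy argument integrates $-Z_t\,\Delta Z$ and requires $u\in L^{1+m}$. We replace this product by a function of $(\Delta Z,Z_t)$ of slower growth whose integral has the same sign.

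Points of the plane are written $\xi=(f,g)$. We order them by
\[
(f,g)\preceq(f',g')\iff f\le f'\text{ and }g\ge g'.
\]

\subsection{A truncated energy inequality}\label{ss:disc}

To avoid questions of regularity we first work on a grid. Let $X$ be a finite set with a measure charging each point. Let $L$ be a self-adjoint operator on $L^2(X)$ whose matrix has nonnegative off-diagonal entries, and suppose that for some $\lambda>0$
\begin{equation}\label{Lprop}
L1\le0,\qquad\langle-Ly,y\rangle\ge\lambda\|y\|_2^2\quad\forall y\in L^2(X).
\end{equation}
Fix $h>0$ and $N\in\mathbb N$. A \emph{grid function} is a sequence $Y=(Y^0,\dots,Y^N)$ of functions on $X$ with $Y^0=0$. At the \emph{nodes} $(x,j)\in X\times\{1,\dots,N\}$ we define
\[
DY:=\Big(LY^j(x),\ \frac{Y^j(x)-Y^{j-1}(x)}h\Big),
\]
and we write $\iint$ for $h\sum_{j=1}^N\int_X$. Since the off-diagonal entries of $L$ are nonnegative,
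\begin{equation}\label{touch}
\Gamma\le Y\quad\Longrightarrow\quad D\Gamma\preceq DY\ \text{ at every node where }\Gamma=Y .
\end{equation}

\begin{lemma}\label{envelope}
Let $\mathcal S\subset\R^2$ be a closed set containing $0$ such that $\xi\in\mathcal S$ and $\xi\preceq\xi'$ imply $\xi'\in\mathcal S$. For every grid function $Y$ there is a grid function $\Gamma\le Y$ with $D\Gamma\in\mathcal S$ at all nodes and $D\Gamma\in\partial\mathcal S$ at the nodes where $\Gamma<Y$.
\end{lemma}

\begin{proof}
The grid functions $\Gamma\le Y$ with $D\Gamma\in\mathcal S$ form a closed set. It is nonempty: take $\Gamma^j\equiv-C$ for $j\ge1$, with $C$ large, and note that $0\preceq D\Gamma$. Choose an element maximizing $\iint\Gamma$. Suppose that at some node $\Gamma<Y$ and $D\Gamma$ is interior to $\mathcal S$. Raising $\Gamma$ slightly at that node preserves the constraints there, and by \eqref{touch} it preserves them at all other nodes. This contradicts maximality.
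\end{proof}

For $A,B\ge1$ let $Q_{A,B}$ be the quadrant $\{f\ge-A,\ g\le B\}$, and set
\[
\ell_{A,B}(f,g):=Ag-Bf-AB,\qquad G_{A,B}(f,g):=(f+A)^+(B-g)^++\ell_{A,B}(f,g).
\]
Then
\begin{equation}\label{Gvalues}
G_{A,B}=-fg\ \text{ on }Q_{A,B},\qquad G_{A,B}=\ell_{A,B}\ \text{ outside the interior of }Q_{A,B}.
\end{equation}
From this one reads off
\begin{align}
G_{A,B}&=-fg+(f+A)(g-B)^+&&\text{if }f\ge0,\label{Gplus}\\
G_{A,B}&=-fg+(B-g)(f+A)^-&&\text{if }g\le0,\label{Gminus}\\
G_{A,B}&\le Bf^-+Ag\,\mathbf 1_{\{g>B\}}&&\text{if }f\le0\text{ or }g\ge0.\label{Gup}
\end{align}
Let $\omega(y):=\min_{z\in\R}\{\frac\lambda2z^2+(y-z)^+\}$. This function is nonnegative, nondecreasing and Lipschitz, and it is positive for $y>0$.

\begin{lemma}\label{energy}
For every grid function $Y$ and all $A,B\ge1$,
\[
\iint G_{A,B}(DY)\ge\int_X\omega(Y^N).
\]
\end{lemma}

\begin{proof}
Take $\Gamma$ from Lemma \ref{envelope} with $\mathcal S=Q_{A,B}$. The function $F=(f+A)^+(B-g)^+$ is nonnegative, is nondecreasing for $\preceq$, and vanishes on $\partial Q_{A,B}$. By \eqref{touch}, $F(DY)\ge F(D\Gamma)$ at every node. Hence
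\[
\iint G_{A,B}(DY)\ge\iint G_{A,B}(D\Gamma)+A\int_X(Y^N-\Gamma^N)-B\iint(Y-\Gamma)\,L1 .
\]
The last term contributes a nonnegative amount, by \eqref{Lprop}. Since $D\Gamma\in Q_{A,B}$,
\[
\iint G_{A,B}(D\Gamma)=\sum_{j=1}^N\langle-L\Gamma^j,\Gamma^j-\Gamma^{j-1}\rangle\ge\frac12\langle-L\Gamma^N,\Gamma^N\rangle\ge\frac\lambda2\|\Gamma^N\|_2^2 .
\]
The definition of $\omega$ now gives the claim.
\end{proof}

\subsection{Superposition of the integrands}

From now on $c$ is a maximum point in \eqref{gamma}. Put $\alpha:=1/(1+c)$ and $\beta:=mc^m/(1+c^m)$, so that $\gamma=\alpha+\beta$. The first-order condition at $c$ is $\alpha(1-\alpha)=\beta(m-\beta)$, that is,
\begin{equation}\label{critical}
\alpha(\gamma-1)=\beta(\gamma-m).
\end{equation}
Set
\[
\delta:=1+m-\gamma>0,\qquad T(s):=\frac{\gamma-m}{1+c^m}\,s^{-\delta},\qquad T_0:=\frac\alpha{1+c^m}.
\]
Since $\beta<m$, we have $T_0>T(1)$. So there is a positive measure $\nu$ on $[1,\infty)$, with an atom at $1$, of total mass $T_0$ and with $\nu((s,\infty))=T(s)$ for $s\ge1$.

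A \emph{path} is a pair of continuous, piecewise smooth, nondecreasing functions $\tilde A,\tilde B:[1,\infty)\to[1,\infty)$ which are both bounded or both unbounded. To a path we attach the increasing family of quadrants $\tilde Q_s:=Q_{\tilde A(s),\tilde B(s)}$ and the functions
\[
\tilde\cG:=\int G_{\tilde A(s),\tilde B(s)}\,d\nu(s),\qquad
\tilde\Lambda_\sigma:=\int\ell_{\tilde A(s\wedge\sigma),\tilde B(s\wedge\sigma)}\,d\nu(s)\quad(\sigma\ge1).
\]
At each point of the plane the integrands are bounded in $s$, by \eqref{Gvalues}. The same formula shows that
\begin{equation}\label{GL}
\tilde\cG=\tilde\Lambda_\sigma\qquad\text{on }\partial\tilde Q_\sigma .
\end{equation}
The linear part of the affine function $\tilde\Lambda_\sigma$ is $\tilde J(\sigma)g-\tilde I(\sigma)f$, where
\[
\tilde J(\sigma):=\int\tilde A(s\wedge\sigma)\,d\nu(s),\qquad\tilde I(\sigma):=\int\tilde B(s\wedge\sigma)\,d\nu(s).
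\]
Moreover $\tilde J'=T\tilde A'$, $\tilde I'=T\tilde B'$ and
\begin{equation}\label{dLambda}
\partial_s\tilde\Lambda_s(f,g)=T(s)\big[\tilde A'(s)\,(g-\tilde B(s))-\tilde B'(s)\,(f+\tilde A(s))\big].
\end{equation}

The \emph{critical path}, for which we omit the tildes, is
\[
A(s):=s+c,\qquad B(s):=1+(cs)^m .
\]
It is adapted to the closed set
\[
\cU:=\{g\ge1+(f+c)^m\}\cup\{f\le0\le g\}.
\]
The boundary of $\cU$ consists of the two arcs
\[
\xi^-(s):=(-s-c,\ 1-s^m),\qquad\xi^+(s):=(cs-c,\ 1+(cs)^m),\qquad s\ge1,
\]
and of the two segments of the coordinate axes joining $0$ to $\xi^\pm(1)$. The point $\xi^-(s)$ lies on the vertical side of $Q_s$, and $\xi^+(s)$ lies on its horizontal side.

\begin{lemma}\label{vanish}
For the critical path,
\begin{equation}\label{Lambda}
\Lambda_s(f,g)=\frac{s^{\gamma-m}}{1+c^m}\,(g-1+s^m)-\frac{s^{\gamma-1}}{1+c}\,(f+c+s),
\end{equation}
and $\cG=0$ on $\partial\cU$.
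\end{lemma}

\begin{proof}
At $s=1$ both sides of \eqref{Lambda} equal $T_0\,\ell_{A(1),B(1)}$. The $s$-derivative of the right-hand side is affine in $(f,g)$. Its coefficient of $g$ is $T(s)=T(s)A'(s)$. By \eqref{critical}, its coefficient of $f$ is
\[
-\alpha(\gamma-1)s^{\gamma-2}=-\beta(\gamma-m)s^{\gamma-2}=-T(s)B'(s).
\]
Its value at $(-A(s),B(s))$ is $(\gamma-\alpha-\beta)s^{\gamma-1}=0$. It therefore agrees with \eqref{dLambda}, which proves \eqref{Lambda}.

Now $\cG(\xi^\pm(s))=\Lambda_s(\xi^\pm(s))=0$ by \eqref{GL}. The two segments lie in $Q_1$ and on the axes, so $\cG=-T_0fg=0$ on them.
\end{proof}

In particular $J(s)=s^{\gamma-m}/(1+c^m)$ and $I(s)=\alpha s^{\gamma-1}$. Since Proposition \ref{maxp} assumes integrability on one side only, we modify the path at large scales. For $R\ge1$ define
\begin{align*}
\cU_R^-&:=\cU\cup\{f\le-A(R)\},&\Theta_R^-&:=R^{\gamma-1}f^-+R^{\gamma-m}g^+,\\
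\cU_R^+&:=\cU\cup\{g\ge B(R)\},&\Theta_R^+&:=\Theta_R^-+(g^+)^{\gamma/m}.
\end{align*}

\begin{lemma}\label{paths}
For each $R\ge1$ and each choice of sign there is a path such that
\[
\tilde\cG\le0\ \text{ on }\partial\cU_R^\pm,\qquad\tilde\cG\le C\,\Theta_R^\pm\ \text{ on }\cU_R^\pm,
\]
where $C$ depends only on $m$.
\end{lemma}

\begin{proof}
Let $R_1:=kR$, with $k>1$ to be chosen depending only on $m$. Both paths will agree with the critical one on $[1,R]$, so that $\tilde\cG=\cG$ on $Q_R$ by \eqref{Gvalues}. Neither of the sets $\cU_R^\pm$ meets $\{f>0>g\}$, so \eqref{Gup} gives
\begin{equation}\label{upper}
\tilde\cG(f,g)\le f^-\int\tilde B\,d\nu+g^+\int_{\{\tilde B<g\}}\tilde A\,d\nu\qquad\text{on }\cU_R^\pm .
\end{equation}

\emph{The sign $-$.} Take $\tilde A(s):=A(s\wedge R)$ and $\tilde B(s):=B(s\wedge R_1)$. Then $\int\tilde A\,d\nu=J(R)$ and $\int\tilde B\,d\nu=I(R_1)$, so \eqref{upper} yields the bound on $\cU_R^-$.

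The set $\partial\cU_R^-$ is obtained from $\partial\cU$ by replacing the arc $\xi^-((R,\infty))$ with the vertical half-line below $\xi^-(R)$. On that half-line $\tilde\cG=\Lambda_R\le0$. By Lemma \ref{vanish}, only the points $\xi^+(\sigma)$ with $\sigma>R$ remain.

If $\sigma\le R_1$, then at such a point $(g-\tilde B(s))^+=(g-B(s))^+$ for all $s$. Since $\tilde A\le A$, formula \eqref{Gplus} gives $\tilde\cG(\xi^+(\sigma))\le\cG(\xi^+(\sigma))=0$. If $\sigma\ge R_1$, the point is interior to none of the $\tilde Q_s$. Hence $\tilde\cG=\tilde\Lambda_{R_1}$ there, and
\[
\frac d{d\sigma}\tilde\cG(\xi^+(\sigma))=mc^m\sigma^{m-1}J(R)-c\,I(R_1)\le\big(\beta-c\,\alpha\,k^{\gamma-1}\big)R^{\gamma-1}.
\]
This is negative for large $k$, so $\tilde\cG(\xi^+(\sigma))\le0$ for all $\sigma$.

\emph{The sign $+$.} For $s\le R_1$ take $\tilde A(s):=A(s)$ and $\tilde B(s):=B(s\wedge R)$. For $s\ge R_1$ take
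\[
\tilde A(s):=A(a(s)),\quad a(s):=R_1\Big(\frac s{R_1}\Big)^{\delta/m},\qquad
\tilde B(s):=B(R)\Big(\frac s{R_1}\Big)^{\theta},\quad\theta:=\frac{1-m}{\gamma-m}\,\delta .
\]
Since $\gamma>1$, we have $0<\theta<\delta$. Therefore
\begin{equation}\label{Ibound}
\tilde I(s)\le\int\tilde B\,d\nu=I(R)+\frac\theta{\delta-\theta}\,T(R_1)B(R)\le C_0R^{\gamma-1},
\end{equation}
where $C_0$ depends on $m$ but \emph{not} on $k$. Given $g>0$, the set $\{\tilde B<g\}$ is contained in $[1,R_1y]$, where $y:=\max\{1,(g/B(R))^{1/\theta}\}$. Thus
\begin{align*}
\int_{\{\tilde B<g\}}\tilde A\,d\nu\le\tilde J(R_1y)&=J(R_1)+\int_{R_1}^{R_1y}Ta'\,ds\\
&\le CR_1^{\gamma-m}y^{\delta(1-m)/m}\le Ck^{\gamma-m}\big(R^{\gamma-m}+g^{(\gamma-m)/m}\big).
\end{align*}
Together with \eqref{upper} and \eqref{Ibound}, this yields the bound on $\cU_R^+$.

The set $\partial\cU_R^+$ is obtained from $\partial\cU$ by replacing $\xi^+((R,\infty))$ with the horizontal half-line to the right of $\xi^+(R)$. On that half-line $\tilde\cG=\Lambda_R\le0$. Only the points $\xi^-(\sigma)$ with $\sigma>R$ remain.

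If $\sigma\le R_1$, the last term of \eqref{Gminus} vanishes at such a point for both paths when $s\ge R_1$. When $s\le R_1$ we have $\tilde A=A$ and $\tilde B\le B$. So $\tilde\cG(\xi^-(\sigma))\le\cG(\xi^-(\sigma))=0$. The other points have the form $\xi^-(a(s))\in\partial\tilde Q_s$ with $s\ge R_1$. By \eqref{GL} and \eqref{dLambda},
\[
\frac d{ds}\tilde\cG(\xi^-(a(s)))=a'\big[\tilde I-ma^{m-1}\tilde J-T\,(a^m+\tilde B-1)\big]\le a'\big[\tilde I-Ta^m\big].
\]
Here $Ta^m\equiv T(1)R_1^{\gamma-1}$. By \eqref{Ibound}, the derivative is nonpositive once $T(1)k^{\gamma-1}\ge C_0$.
\end{proof}

\subsection{From the grid to the manifold}

\begin{proof}[Proof of Proposition \ref{maxp}]
The hypotheses also hold on shorter time intervals, so it suffices to show that $Z(\tau)\le0$. They are preserved, with $\tau$ rescaled, if $(u,w,Z)(x,t)$ is replaced by $S^{-1}(u,w,Z)(x,S^{1-m}t)$ for some $S>0$. We may therefore assume $-1<w<c$.

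Put $f:=u-w$ and $g:=u^m-w^m$. These functions have the same sign, and $g<1+(f+c)^m$. Hence
\begin{equation}\label{outside}
(f,g)\notin\cU\setminus\{0\}\qquad\text{a.e.\ in }\Omega_\tau .
\end{equation}
Fix a sign for which $u^\pm\in L^\gamma(\Omega_\tau)$, and fix $R\ge1$. Take the path and the constant of Lemma \ref{paths}, and set $E_R:=C\,\Theta_R^\pm\,\mathbf 1_{\cU_R^\pm}$. This function is nonnegative, upper semicontinuous and nonincreasing for $\preceq$.

\emph{Step 1: the estimate on a grid.} Let $V$ be a grid function. Lemma \ref{envelope}, applied to $-V$ and $\mathcal S=-\cU_R^\pm$, gives $Y\ge V$ with $DY\in\cU_R^\pm$ at all nodes and $DY\in\partial\cU_R^\pm$ where $Y>V$. Where $Y>V$ we have $\tilde\cG(DY)\le0$. Where $Y=V$ we have $\tilde\cG(DY)\le E_R(DY)\le E_R(DV)$, by \eqref{touch}. Integrating Lemma \ref{energy} with respect to $\nu$, we get
\begin{equation}\label{gridest}
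T_0\int_X\omega(V^N)\le T_0\int_X\omega(Y^N)\le\iint\tilde\cG(DY)\le\iint E_R(DV).
\end{equation}

\emph{Step 2: passage to the limit.} For $\varepsilon\in(0,1)$ let $P_\varepsilon:=(\mathrm{Id}-\varepsilon\Delta)^{-1}$ be the Dirichlet resolvent on $\Omega$. It is a symmetric, positivity preserving contraction of $L^1(\Omega)$ with $P_\varepsilon1\le1$, and it tends strongly to the identity as $\varepsilon\to0$. Let $L_\varepsilon:=(P_\varepsilon-\mathrm{Id})/\varepsilon$. Testing \eqref{subZ} with $P_\varepsilon\phi$, where $0\le\phi\in C_c^\infty(\Omega)$, gives
\begin{equation}\label{yosida}
L_\varepsilon Z\ge P_\varepsilon f\qquad\text{a.e.\ in }\Omega_\tau .
\end{equation}

Let $X$ be a finite partition of $\Omega$ into sets of positive measure and diameter at most $1/N$, and let $\Pi$ be the averaging operator over its cells. We identify functions on $X$ with step functions. The operator $L:=\Pi L_\varepsilon$ on $L^2(X)$ satisfies the assumptions of Subsection \ref{ss:disc} with $\lambda=\lambda_1/(1+\lambda_1)$, where $\lambda_1>0$ is the first Dirichlet eigenvalue of $\Omega$. In particular $\omega$ does not depend on $N$ or $\varepsilon$.

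Take $h:=\tau/N$, $V^0:=0$ and $V^j:=\Pi Z(jh)$ for $j\ge1$. For $t\in((j-1)h,jh]$ put
\[
f_N(t):=\Pi L_\varepsilon\Pi Z(jh),\qquad g_N(t):=\frac1h\int_{(j-1)h}^{jh}\Pi g(s)\,ds .
\]
From $Z(0)\le0$ and $Z_t\le g$ we get $(f_N,g_N)\preceq DV$. So \eqref{gridest} implies
\[
T_0\int_\Omega\omega(\Pi Z(\tau))\,d\mu\le\int_{\Omega_\tau}E_R(f_N,g_N)\,d\mu\,dt .
\]
As $N\to\infty$, $(f_N,g_N)\to(L_\varepsilon Z,g)$ in $L^1(\Omega_\tau)$. For the sign $+$ we have $g^+\in L^{\gamma/m}(\Omega_\tau)$, so the functions $(g_N^+)^{\gamma/m}$ are uniformly integrable by Jensen's inequality. For either sign, then, the sequence $E_R(f_N,g_N)$ is uniformly integrable. Passing to an a.e.\ convergent subsequence, and using upper semicontinuity and then \eqref{yosida}, we obtain
\[
T_0\int_\Omega\omega(Z(\tau))\,d\mu\le\int_{\Omega_\tau}E_R(L_\varepsilon Z,g)\,d\mu\,dt\le\int_{\Omega_\tau}E_R(P_\varepsilon f,g)\,d\mu\,dt .
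\]
Letting $\varepsilon\to0$ in the same way gives
\begin{equation}\label{ABP}
T_0\int_\Omega\omega(Z(\tau))\,d\mu\le\int_{\Omega_\tau}E_R(f,g)\,d\mu\,dt .
\end{equation}

\emph{Step 3: the limit $R\to\infty$.} We use \eqref{outside} and $E_R(0)=0$. For the sign $-$, the integrand in \eqref{ABP} vanishes unless $f\le-A(R)$. In that case $g<0$, and the integrand is at most $C(f^-)^\gamma$. For the sign $+$, it vanishes unless $g\ge B(R)$. In that case $f>0$, and it is at most $C(g^+)^{\gamma/m}$. In both cases the majorant is integrable and independent of $R$. So the right-hand side of \eqref{ABP} tends to $0$ as $R\to\infty$, and $Z(\tau)\le0$.
\end{proof}

\section{Local approximation and Kato's inequality}\label{sec:kato}

We show that an admissible solution is locally a limit of bounded solutions, for which Kato's inequality is available. Let $\dn$ denote the outer normal derivative on $\partial\Omega$ and $d\Sigma$ the surface measure. Let $\psi_0\in\mathcal T$ solve $-\Delta\psi_0=1$, so that $\psi_0>0$ in $\Omega$.

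We say that $w$ \emph{has data} $(w_0,\eta)\in L^1(\Omega)\times L^1(\partial\Omega\times(0,\tau))$ if, for a.e.\ $t\in(0,\tau)$ and all $\psi\in\mathcal T$,
\begin{equation}\label{green}
\int_0^t\!\!\int_\Omega w^m\Delta\psi\,d\mu\,ds=\int_\Omega(w(t)-w_0)\,\psi\,d\mu+\int_0^t\!\!\int_{\partial\Omega}\eta\,\dn\psi\,d\Sigma\,ds .
\end{equation}
The next lemma is standard, and we recall its proof.

\begin{lemma}\label{bounded}
Consider countably many pairs $(w_0,\eta)\in C_c^\infty(\Omega)\times C_c^\infty(\partial\Omega\times(0,\tau))$. To each of them one can assign a function $w\in L^\infty(\Omega_\tau)\cap C([0,\tau];L^1(\Omega))$ with these data, in such a way that any two of the functions, $w$ and $\hat w$, satisfy \eqref{katoineq} in $\mathcal D'(\Omega_\tau)$ and
\begin{equation}\label{contr}
\max_{t\in[0,\tau]}\int_\Omega|w-\hat w|(t)\,\psi_0\,d\mu\le C_\Omega\big(\|w_0-\hat w_0\|_1+\|\eta-\hat\eta\|_1\big).
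\end{equation}
\end{lemma}

\begin{proof}
Let $\varphi_j(r):=r(r^2+j^{-2})^{(m-1)/2}$, so that $\varphi_j'(r)\ge m(1+r^2)^{(m-1)/2}$. By the classical theory \cite[Chapter V]{LSU}, the problem
\[
\partial_tw_j=\Delta\varphi_j(w_j)\ \text{ in }\Omega_\tau,\qquad\varphi_j(w_j)=\eta\ \text{ on }\partial\Omega\times(0,\tau),\qquad w_j(0)=w_0
\]
has a smooth solution, bounded uniformly in $j$. Two such solutions satisfy
\[
\partial_t(w_j-\hat w_j)^\pm\le\Delta\big(\varphi_j(w_j)-\varphi_j(\hat w_j)\big)^\pm .
\]
Multiplying by $\psi_0$ and integrating by parts gives \eqref{contr} for them.

Testing the equation with $\chi^2\varphi_j(w_j)$, where $\chi\in C_c^\infty(\Omega)$, bounds $\varphi_j(w_j)$ in $L^2((0,\tau);H^1_{\loc})$. Hence $w_j$ is bounded in the same space, and $\partial_tw_j$ is bounded in $L^2((0,\tau);H^{-1}_{\loc})$. By the Aubin--Lions lemma a subsequence, which can be taken the same for all pairs, converges a.e.\ to a bounded function in $C([0,\tau];L^2_{\loc}(\Omega))$. All the stated properties pass to the limit.
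\end{proof}

\begin{proof}[Proof of Theorem \ref{kato}]
Let $u$ be an admissible solution, represented by a Borel function, and let $\tau>0$.

\emph{Step 1: choice of the domain.} Put $U(t):=\int_0^tu^m\,ds$. Definition \ref{defsol} gives $\Delta U(t)=u(t)-u_0$ in $\mathcal D'(M)$ for a.e.\ $t$. By local elliptic estimates, $U\in L^1((0,\tau);W^{1,1}_{\loc}(M))$.

Let $\mathcal E:M\to[0,\infty)$ be smooth and proper. By Sard's theorem, the coarea formula and Fubini's theorem, the set $\Omega=\{\mathcal E<r\}$ has the following properties for a.e.\ large $r$: its boundary is smooth; the restriction $\eta$ of $u^m$ to $\partial\Omega\times(0,\tau)$ is integrable; and for a.e.\ $t$ the trace of $U(t)$ on $\partial\Omega$ is $\int_0^t\eta\,ds$.

A function $\psi\in\mathcal T$, extended by zero, is Lipschitz and compactly supported in $M$. Therefore
\[
\int_\Omega(u(t)-u_0)\,\psi\,d\mu=-\int_\Omega\langle\nabla U(t),\nabla\psi\rangle\,d\mu .
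\]
One more integration by parts shows that $u$ has data $(u_0,\eta)$. Compare \cite[Proposition 3.1]{GMP}.

\emph{Step 2: comparison of potentials.} Choose smooth, compactly supported pairs $(w_{0,k},\eta_k)$ converging to $(u_0,\eta)$ in $L^1$, and take $w_k$ from Lemma \ref{bounded}. Let $\Psi_k\ge0$ be the Green potential of $|u_0-w_{0,k}|$ in $\Omega$, and let $H_k(t)\ge0$ be the Poisson integral of $|\eta-\eta_k|(t)$. Thus, for $\psi\in\mathcal T$,
\begin{align*}
\int_\Omega\Psi_k\,\Delta\psi\,d\mu&=-\int_\Omega|u_0-w_{0,k}|\,\psi\,d\mu,\\
\int_\Omega H_k(t)\,\Delta\psi\,d\mu&=\int_{\partial\Omega}|\eta-\eta_k|(t)\,\dn\psi\,d\Sigma .
\end{align*}
The choice $\psi=\psi_0$ shows that $\Psi_k\to0$ in $L^1(\Omega)$ and $H_k\to0$ in $L^1(\Omega_\tau)$. Define
\[
Z(t):=\int_0^t(u^m-w_k^m-H_k)\,ds-\Psi_k .
\]
Then $Z(0)\le0$ and $Z_t\le u^m-w_k^m$. If $0\le\psi\in\mathcal T$, then $\dn\psi\le0$, so subtracting the identities \eqref{green} for $u$ and $w_k$ yields \eqref{subZ} with $w=w_k$. By Proposition \ref{maxp}, $Z\le0$. The same argument applies to $-u$ and $-w_k$. Hence
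\[
\Big|\int_0^t(u^m-w_k^m)\,ds\Big|\le\Psi_k+\int_0^\tau H_k\,ds\longrightarrow0\qquad\text{in }L^1(\Omega).
\]
By \eqref{green}, $w_k(t)\to u(t)$ in $\mathcal D'(\Omega)$ for a.e.\ $t$.

\emph{Step 3: conclusion.} By \eqref{contr}, $(w_k)$ is a Cauchy sequence in $C([0,\tau];L^1_{\loc}(\Omega))$, and by Step 2 its limit is $u$. Since $r$ and $\tau$ can be arbitrarily large, $u\in C([0,\infty);L^1_{\loc}(M))$.

Given a second admissible solution $v$, choose the same $r$ for both, and apply Lemma \ref{bounded} to both sequences of data at once. Inequality \eqref{katoineq} holds for the approximations, and it passes to the limit in $L^1_{\loc}(\Omega_\tau)$.
\end{proof}

\section{Nonuniqueness below the critical exponent}\label{sec:wild}

Fix $q\in[1,\gamma)$. Let $K:=\{(f,g):g=f^m\}$, and in this section write $DZ:=(\Delta Z,Z_t)$. If $(\bar u,\bar u^m)+DZ$ takes values in $K$, then $\bar u+\Delta Z$ solves the equation. We shall reach $K$ by adding oscillations to an arbitrary $Z$.

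\subsection{The staircase}

For $\rho>1$ set
\[
\kappa_1:=\frac{\rho+c}{1+c}>1,\qquad\kappa_2:=\frac{\rho^m(1+c^m)}{\rho^m+c^m}>1 .
\]
At $\rho=1$ the product $\kappa_1\kappa_2$ equals $1$ and has derivative $\alpha+\beta=\gamma$. We can therefore fix $\rho>1$ and $\vartheta$ with
\begin{equation}\label{gap}
\rho^q<\vartheta<\kappa_1\kappa_2 .
\end{equation}
Let $\pi_1(f,g):=(g^{1/m},g)$ and $\pi_2(f,g):=(f,f^m)$ be the horizontal and vertical projections onto $K$. Define
\[
S_i\xi:=\pi_i\xi+\kappa_i(\xi-\pi_i\xi),\qquad S:=S_2\circ S_1,\qquad b(f,g):=|f-g^{1/m}| .
\]
The maps $S_i$ are continuous and odd, and they fix the points of $K$.

\begin{lemma}\label{defect}
There is a continuous function $d$ on $\R^2$ which vanishes on $K$ and satisfies $d\ge b^q$ and $d\circ S\le\vartheta\,d$.
\end{lemma}

\begin{proof}
For $s>0$ let $\mathcal K_s:=\{g\ge f^m,\ f\ge-s,\ g\le(cs)^m\}$. Take $(f,g)\in\mathcal K_s$, and write $S_1(f,g)=(f',g)$ and $S(f,g)=(f',g')$. Both points lie on or above $K$, and
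\begin{align*}
f'&=\kappa_1f-(\kappa_1-1)g^{1/m}\ge-\kappa_1s-(\kappa_1-1)cs=-\rho s,\\
g'&=\kappa_2g-(\kappa_2-1)(f')^m\le\kappa_2(cs)^m+(\kappa_2-1)(\rho s)^m=(c\rho s)^m .
\end{align*}
So $S(\pm\mathcal K_s)\subset\pm\mathcal K_{\rho s}$. Also $b\le(1+c)s$ on $\pm\mathcal K_s$, and every compact set lies in $\mathcal K_s\cup(-\mathcal K_s)$ for some $s$. By \eqref{gap}, the series
\[
d:=\sum_{j\ge0}\vartheta^{-j}\,(b\circ S^j)^q
\]
converges locally uniformly. Its sum has the required properties.
\end{proof}

\subsection{Oscillations and iteration}

Let $\mathcal O$ be a coordinate ball whose closure lies in a chart with coordinates $(x_1,\dots,x_n)$. We choose it, together with $t_1<t_2$, so that $\mathcal C:=\mathcal O\times(t_1,t_2)\Subset\mathcal V$.

\begin{lemma}\label{osc}
Let $\xi\in C(\overline{\mathcal C};\R^2)$ take values in $K$ outside a compact subset of $\mathcal C$. Let $F\in C(\R^2)$ vanish on $K$, and let $i\in\{1,2\}$ and $\varepsilon>0$. Then there is $\zeta\in C_c^\infty(\mathcal C)$ with $|\zeta|\le\varepsilon$ such that
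\[
\int_{\mathcal O}F(\xi+D\zeta)\,d\mu\le\frac1{\kappa_i}\int_{\mathcal O}F(S_i\xi)\,d\mu+\varepsilon\qquad\text{for every }t\in[t_1,t_2].
\]
Moreover $|\Delta\zeta|\le\kappa_1b(\xi)+\varepsilon$ if $i=1$, and $|\Delta\zeta|\le\varepsilon$ if $i=2$.
\end{lemma}

\begin{proof}
Write $\xi-\pi_i\xi=a\,\mathbf e_i$, where $a\in C_c(\mathcal C)$ and $\mathbf e_1,\mathbf e_2$ is the standard basis. For $i=1$ we have $|a|=b(\xi)$. Let $\chi$ be the $1$-periodic function equal to $\kappa_i-1$ on $[0,1/\kappa_i)$ and to $-1$ on $[1/\kappa_i,1)$. It has mean zero and $|\chi|\le\kappa_i$. Since $F(\pi_i\xi)=0$,
\[
\int_0^1F\big(\xi+a\,\chi(y)\,\mathbf e_i\big)\,dy=\kappa_i^{-1}F(S_i\xi)\qquad\text{in }\overline{\mathcal C}.
\]
Replace $a$ by a uniformly close function in $C_c^\infty(\mathcal C)$, and $\chi$ by a mollification. The identity then holds up to an arbitrarily small uniform error.

Let $\chi_1,\chi_2$ be periodic functions with $\chi_1'=\chi_2''=\chi$. For large $N$ put
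\[
\zeta:=\frac{a}{N^2|\nabla x_1|^2}\,\chi_2(Nx_1)\quad\text{if }i=1,\qquad
\zeta:=\frac a{N^3}\,\chi_1(Nx_1+N^3t)\quad\text{if }i=2 .
\]
Then $D\zeta=a\,\chi(Nx_1+y_0)\,\mathbf e_i+O(1/N)$ uniformly, with $y_0=0$ if $i=1$ and $y_0=N^3t$ if $i=2$. The function $(x,t,y)\mapsto F(\xi+a\,\chi(y)\,\mathbf e_i)$ is uniformly continuous, and periodic in $y$. Averaging over periods in $x_1$, we find
\[
\int_{\mathcal O}F(\xi+D\zeta)\,d\mu\longrightarrow\int_{\mathcal O}\int_0^1F\big(\xi+a\,\chi(y)\,\mathbf e_i\big)\,dy\,d\mu
\]
as $N\to\infty$, uniformly in $t$. All the assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wild}]
Take any $Z_0\in C_c^\infty(\mathcal C)$ and $\varepsilon>0$, and put $\varepsilon_k:=2^{-k}\varepsilon$. Given $Z_k\in C_c^\infty(\mathcal C)$, set
\[
\xi_k=(f_k,g_k):=(\bar u,\bar u^m)+DZ_k,\qquad e_k:=\max_{t\in[t_1,t_2]}\int_{\mathcal O}d(\xi_k)\,d\mu .
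\]
Apply Lemma \ref{osc} to $\xi_k$, with $i=1$, $F=d\circ S_2$ and error $\varepsilon_k$, to get $\zeta$. Apply it again to $\xi_k+D\zeta$, with $i=2$, $F=d$ and error $\varepsilon_k$, to get $\zeta'$. Let $Z_{k+1}:=Z_k+\zeta+\zeta'$. Then $|Z_{k+1}-Z_k|\le2\varepsilon_k$ and, by Lemma \ref{defect},
\[
e_{k+1}\le\frac\vartheta{\kappa_1\kappa_2}\,e_k+2\varepsilon_k,\qquad
\max_t\|\Delta Z_{k+1}-\Delta Z_k\|_{L^q(M)}\le\kappa_1e_k^{1/q}+C\varepsilon_k .
\]
By \eqref{gap}, $e_k$ decays geometrically. Hence $Z_k$ converges uniformly to some $Z$, and $\Delta Z_k\to\Delta Z$ in $C([0,\infty);L^q(M))$.

Put $u:=\bar u+\Delta Z$. Outside $\mathcal C$ we have $(f_k,g_k)=(u,u^m)$ a.e. In $L^q(\mathcal C)$ we have $f_k\to u$, and $f_k-g_k^{1/m}\to0$ because $d\ge b^q$. So $g_k\to u^m$ in $L^{q/m}(\mathcal C)$. Since $\partial_tf_k=\Delta g_k$ in $\mathcal D'(M\times(0,\infty))$, the function $u$ is a distributional solution, and $u-\bar u$ is supported in $\overline{\mathcal C}$.

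Finally, $|Z-Z_0|\le4\varepsilon$, and the compactly supported function $Z$ is determined by $\Delta Z=u-\bar u$. Varying $Z_0$ and $\varepsilon$ gives infinitely many solutions.
\end{proof}

\section{Proof of the results for the elliptic equation}\label{sec:ell}

We first record that \KO{p} also excludes distributional subsolutions. The argument is the classical one of Keller and Osserman \cite{K,O}.

\begin{lemma}\label{sub}
Suppose that $M$ satisfies \KO{p}. If $0\le W\in L^p_{\loc}(M)$ and $\Delta W\ge\kappa W^p$ in $\mathcal D'(M)$ for some $\kappa>0$, then $W=0$.
\end{lemma}

\begin{proof}
By scaling we may take $\kappa=1$. Being nonnegative and subharmonic, $W$ belongs to $L^\infty_{\loc}\cap H^1_{\loc}$. Let $(\Omega_k)$ be a smooth exhaustion of $M$. Let $V_k\ge0$ solve $\Delta V_k=V_k^p$ in $\Omega_k$, with a constant boundary value larger than $\|W\|_{L^\infty(\Omega_{k+1})}$. Testing with $(W-V_k)^+$ shows that $W\le V_k$.

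On a small geodesic ball of radius $r_0$, let $r$ be the distance from the centre. For large $C$, the function $C(r_0^2-r^2)^{-2/(p-1)}$ is a supersolution there which blows up at the boundary. So $(V_k)$ is locally bounded, and a subsequence converges in $C^2_{\loc}$ to a solution $V\ge W$ of \eqref{ell}. By the strong maximum principle $V$ is either positive or zero, and \KO{p} excludes the first case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{geom}]
(i) Suppose that $W$ is a positive solution of \eqref{ell}. Let $R\ge1$ and $k:=2(p+1)/(p-1)$. Let $\chi$ be a $1$-Lipschitz cut-off function equal to $1$ on $B_R$ and to $0$ outside $B_{2R}$. Testing the equation with $W\chi^k$ gives
\[
\int_MW^{p+1}\chi^k\,d\mu\le\frac{k^2}4\int_MW^2\chi^{k-2}|\nabla\chi|^2\,d\mu .
\]
Since $k-2=2k/(p+1)$, H\"older's inequality bounds the left-hand side by $C\mu(B_{2R})$. Hence
\begin{equation}\label{L2}
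\int_{B_R}W^2\,d\mu\le C\mu(B_{2R}).
\end{equation}

Let $y(t):=((p-1)t)^{-1/(p-1)}$ and $z(x,t):=(W(x)-y(t))^+$. Where $z>0$ we have $z_t=y^p\le W^p=\Delta W$, so $z$ is a weak subsolution of the heat equation. On each ball it vanishes for small $t$, and we set $z(\cdot,0)=0$. We now apply Grigor'yan's argument \cite[Theorem 9.2]{Gri} to $z$.

Let $0\le s<t$, and let $r$ be the distance from the centre of the balls. For $\sigma\in[s,t]$ put
\[
\zeta(x,\sigma):=-\frac{((r(x)-R)^+)^2}{4(2t-s-\sigma)},\qquad\text{so that}\quad\partial_\sigma\zeta+|\nabla\zeta|^2\le0 .
\]
Let $\chi$ now equal $1$ on $B_{2R}$ and $0$ outside $B_{4R}$, with $|\nabla\chi|\le1/R$. Testing with $z\chi^2e^\zeta$ and using Young's inequality, we get
\[
\frac d{d\sigma}\int_Mz^2\chi^2e^\zeta\,d\mu\le4\int_Mz^2|\nabla\chi|^2e^\zeta\,d\mu\le\frac C{R^2}\,\mu(B_{8R})\,e^{-\frac{R^2}{8(t-s)}},
\]
where the last step uses $z\le W$ and \eqref{L2}. Consequently
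\[
\int_{B_R}z(t)^2\,d\mu\le\int_{B_{4R}}z(s)^2\,d\mu+\frac{C(t-s)}{R^2}
\quad\text{if}\quad t-s\le h(R):=\frac{R^2}{8\log(2+\mu(B_{8R}))}.
\]
By \eqref{vol}, $\sum_jh(4^jR)=\infty$. Iterating with the radii $4^jR$, we reach time $0$ in finitely many steps and obtain $\int_{B_R}z(t)^2\,d\mu\le Ct/R^2$. Letting $R\to\infty$ gives $z=0$. So $W\le y(t)$ for all $t>0$, which contradicts $W>0$.

\smallskip
(ii) Let $M:=\R\times\mathbb S^1\times\mathbb T^{n-2}$, with coordinates $(x,y,z)$ and $y\in[-\pi,\pi]$. Choose a smooth function $\theta:\mathbb S^1\to[0,1]$ which vanishes for $|y|\le\pi/2$ and equals $1$ for $|y|\ge2$. Put
\[
a(x):=e^{x^2},\qquad\Phi(x):=2\int_0^xa(s)\,ds,\qquad\varrho(x,y):=1+a(x)\theta(y),
\]
and give $M$ the metric
\[
\varrho\,\big(dx^2+a^{-1}dy^2\big)+\big(\sqrt a\,e^{\Phi}\big)^{2/(n-2)}\,|dz|^2 .
\]
It dominates $dx^2$ and the function $x$ is proper, so $M$ is complete. The volume density is $\varrho\,e^\Phi$. On functions of $(x,y)$ we therefore have
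\[
\Delta=\varrho^{-1}\big(\partial_x^2+2a\,\partial_x+a\,\partial_y^2\big).
\]

Let $W:=\varepsilon e^x(\cos y)^+$. Where $W>0$ we have $\varrho=1$ and $\Delta W=(1+a)W$. Given $p>1$, choose $\varepsilon>0$ so that $(\varepsilon e^x)^{p-1}\le a(x)$ for all $x$. By the elliptic Kato inequality, $\Delta W\ge W^p$ in $\mathcal D'(M)$. So \KO{p} fails, by Lemma \ref{sub}.

Next choose a smooth function $\chi$ on $\mathbb S^1$ with $\chi(y)=-y^2$ for $|y|\le2$, and set $\Psi:=\sqrt{1+x^2}+\chi(y)+C$. Then
\[
\Delta\Psi\le\varrho^{-1}\big(1+a\,(2+\chi'')\big).
\]
The right-hand side is at most $1$ for $|y|\le2$. It is bounded for $|y|\ge2$, where $\varrho=1+a$. For large $C$ we thus have $\Psi>0$ and $\Delta\Psi\le\Psi$, and $\Psi\to\infty$ at infinity. The existence of such a function implies stochastic completeness, by Khas'minskii's criterion \cite[Section 6]{Gri}.
\end{proof}

\section{Proof of the uniqueness theorems}\label{sec:uniq}

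\begin{proof}[Proof of Theorem \ref{equiv}]
Assume (a), and let $u,v$ be as in (b) or (d). In both cases \eqref{katoineq} holds and $(u-v)^+(t)\to0$ in $L^1_{\loc}(M)$ as $t\to0^+$. For (b) this follows from Theorem \ref{kato}. For (d), \eqref{katoineq} follows from the classical Kato inequality, because $\Delta(u^m-v^m)$ is locally integrable; see \cite[Proposition 2.2]{GMP}.

Fix $\tau>0$. Testing \eqref{katoineq} with $(\tau-t)^+\psi(x)$, where $0\le\psi\in C_c^\infty(M)$, gives
\[
\Delta W\ge\int_0^\tau(u-v)^+\,dt\quad\text{in }\mathcal D'(M),\qquad W:=\int_0^\tau(\tau-t)\,(u^m-v^m)^+\,dt .
\]
Since $(u^m-v^m)^+\le2\,((u-v)^+)^m$, H\"older's inequality yields
\[
W\le2\tau^{2-m}\Big(\int_0^\tau(u-v)^+\,dt\Big)^m .
\]
So $W\in L^{1/m}_{\loc}(M)$ and $\Delta W\ge\kappa W^{1/m}$ for some $\kappa>0$. By Lemma \ref{sub}, $W=0$. As $\tau$ is arbitrary, $u\le v$. This proves (b) and, after exchanging $u$ and $v$, also (d). Clearly (b) implies (c).

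If (a) fails, let $W$ be a positive solution of $\Delta W=W^{1/m}$. Then
\begin{equation}\label{separable}
u(x,t):=\big((1-m)\,t\big)^{\frac1{1-m}}\,W(x)^{\frac1m}
\end{equation}
is a nontrivial, nonnegative strong solution. It is continuous on $M\times[0,\infty)$ and vanishes at $t=0$. Hence (b), (c) and (d) all fail.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $q\ge\gamma$, every distributional solution in $L^q_{\loc}(M\times[0,\infty))$ is admissible. Under \KO{1/m} it is therefore unique, by Theorem \ref{equiv}. If \KO{1/m} fails, \eqref{separable} is a nontrivial locally bounded solution with zero datum. If $q<\gamma$, Theorem \ref{wild} with $\bar u=0$ provides nontrivial solutions in $L^q(M\times(0,\infty))$ with zero datum.
\end{proof}

\end{document}
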